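\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cal}[1]{\mathcal{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\carea}{c_{\rm area}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\let\phi=\varphi

\begin{document}
\title[Entropy of the thick part]{The entropy of the Teichm\"uller flow on the thick part of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a surface of genus $g$ with $m$ punctures, consider the orbits of the Teichm\"uller flow along which the hyperbolic systole is at least $\eps$. We show that the topological entropy of this compact set and the growth rate of its periodic orbits are both $6g-6+2m-\frac{2}{\pi}\carea\,\eps+O(\eps^{1+1/100})$, where $\carea$ is the area Siegel--Veech constant. An analogous formula holds for the flat systole on every affine invariant manifold. Moreover, for every flat surface we find the first order asymptotics of the Hausdorff dimension of the set of $\eps$-badly approximable directions.
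\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $m$ punctures, where $3g-3+m\geq 2$. Write ${\cal Q}(S)$ for the moduli space of area one holomorphic quadratic differentials on $S$, with at most simple poles at the punctures, and $\Phi^t$ for the \emph{Teichm\"uller flow}. If $n_U(r)$ is the number of periodic orbits of period at most $r$ contained in a set $U$, put
\[\underline\delta(U)=\liminf_{r\to\infty}\frac1r\log n_U(r),\qquad
\overline\delta(U)=\limsup_{r\to\infty}\frac1r\log n_U(r).\]

Eskin and Mirzakhani \cite{EMi11} found the asymptotic number of all periodic orbits. Its exponential growth rate is $6g-6+2m$. Hamenst\"adt \cite{H10} proved that this number is also the supremum of $\underline\delta(K)$, and of the topological entropy $\htop(K)$, over all compact invariant sets $K$. Counting in strata and the measure of maximal entropy were subsequently treated in \cite{EMR19,H13,H11}. To our knowledge, it has not been determined how fast the supremum is approached.

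There is a canonical exhaustion for which this can be asked. Let $K_\eps$ be the set of all $q\in{\cal Q}(S)$ such that, for every $t\in\R$, the hyperbolic surface underlying $\Phi^tq$ has no closed geodesic shorter than $\eps$. These sets are compact and invariant, and every compact invariant set lies in one of them. Let $\carea$ be the \emph{area Siegel--Veech constant} of the principal stratum. Thus $\carea\pi R^2$ is the mean, for the Lebesgue probability measure, of the total area of the flat cylinders of circumference at most $R$.

\begin{theo}\label{thm1}
As $\eps\to0$, each of the numbers $\htop(K_\eps)$, $\underline\delta(K_\eps)$, $\overline\delta(K_\eps)$ equals
\[6g-6+2m-\frac{2}{\pi}\,\carea\,\eps+O(\eps^{1+1/100}).\]
\end{theo}

By \cite{EKZ14}, $\frac{\pi^2}{3}\carea=\lambda_1+\dots+\lambda_g-\frac{5g-5-m}{18}$, where the $\lambda_i$ are the nonnegative Lyapunov exponents of the Hodge bundle. For a sphere with $m$ punctures the main term is therefore $2m-6-\frac{m+5}{3\pi^3}\eps$.

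The group ${\rm SL}(2,\R)$ acts on each stratum of area one abelian or quadratic differentials. We allow marked points and count them as singular points, and we assume that there is at least one singular point. By \cite{EMi18,EMM15}, every orbit closure is an \emph{affine invariant manifold} $\M$. This means that the cone over $\M$ is a properly immersed orbifold, given by real linear equations in period coordinates, whose Lebesgue measure induces an ergodic invariant probability measure $\nu$ on $\M$. Components of strata are examples. Let $h(\M)$ be the complex dimension of the cone.

Let $\ell(q)$ be the length of a shortest saddle connection of $q$. There is a number $c(\M)>0$ such that the $\nu$-mean of the number of oriented directions containing a saddle connection of length at most $R$ equals $c(\M)\pi R^2$. For the torus, $c(\M)=6/\pi^2$.

\begin{theo}\label{thm2}
Let $\M$ be any affine invariant manifold and let $K_\eps(\M)=\{q\in\M\mid\ell(\Phi^tq)\geq\eps\text{ for all }t\}$. As $\eps\to 0$, each of the numbers $\htop(K_\eps(\M))$, $\underline\delta(K_\eps(\M))$, $\overline\delta(K_\eps(\M))$ equals
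\[h(\M)-c(\M)\,\eps^2+O(\eps^{2+1/50}).\]
\end{theo}

The same constant governs the directions on a single surface. Let $r_\theta$ be the rotation by $\theta$ and define
\[{\rm Bad}(q,\eps)=\{\theta\mid\liminf_{t\to\infty}\ell(\Phi^tr_\theta q)\geq\eps\}.\]
Kleinbock and Weiss \cite{KW04} showed that the union of these sets has Hausdorff dimension one. Marchese, Trevi\~no and Weil \cite{MTW18} obtained the bounds
\[1-C_1\frac{\eps^{b}}{|\log\eps|}\leq\dim_H{\rm Bad}(q,\eps)\leq 1-C_2\frac{\eps^2}{|\log\eps|}\]
for translation surfaces, with an exponent $b\leq1$ depending on the stratum, and they asked whether the correct exponent is $2$. First order asymptotics are due to Hensley \cite{He92} for the torus, and to Marchese \cite{Ma19} for non-uniform Fuchsian lattices, which is the setting of Veech surfaces. We show

\begin{theo}\label{thm3}
Let $q$ be any area one abelian or quadratic differential and let $\M$ be its orbit closure. Then
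\[\dim_H{\rm Bad}(q,\eps)=1-\frac{c(\M)}{2}\,\eps^2+o(\eps^2).\]
\end{theo}

The proofs compare the loss of entropy with the frequency of excursions into the thin part. This principle is familiar from open dynamical systems \cite{KL09}, and Simmons \cite{Si18} used it for badly approximable matrices. We apply it on time intervals whose length is a small multiple of $\eps^{-2}$. The main point is that on such an interval, excursions caused by non-parallel saddle connections rarely occur together. This is derived from the counting method of Eskin and Masur \cite{EM01}. Successive time intervals are linked by a function satisfying a drift inequality, as in \cite{CE15,A21}.

Section 2 collects the results we quote. In Section 3 we estimate the set of points on a horocycle which make an excursion. In Section 4 we use the spectral gap to construct a drift function and to compute the escape rate from the thick part. Theorem \ref{thm3} is shown in Section 5. In Section 6 we pass from escape rates to entropy and periodic orbits and obtain Theorem \ref{thm2}. Section 7 is devoted to Theorem \ref{thm1}.

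\section{Saddle connections and recurrence}

Fix an affine invariant manifold $\M$ with measure $\nu$, and put $h=h(\M)$. The letter $C$ and the symbol $O(\cdot)$ stand for varying constants which only depend on $\M$. Write $G={\rm SL}(2,\R)$ and
\[a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
\bar u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\]
so that $\Phi^tq=a_tq$. A saddle connection has two holonomy vectors $\pm v\in\R^2$. Cylinders are maximal, and their \emph{modulus} is height divided by circumference. The function $\ell$ is bounded above, and the sets $\{\ell\geq r\}$ are compact. Put
\[f=\ell^{-6/5}.\]
Then $f(gq)\leq\Vert g\Vert^{6/5}f(q)$ for $g\in G$.

\begin{theorem}\label{known}
There is a number $\lambda\in(0,1)$ such that the following holds.
\begin{enumerate}
\item {\rm (\cite{EM01}, Theorem 5.1)} Each $q\in\M$ has at most $C\ell(q)^{-11/10}$ saddle connections of length at most $10$.
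\item {\rm (\cite{EM01,At06}, see Section 6 of \cite{AG13})} For $q\in\M$ and $t\geq0$,
\[\int_{-3}^3f(a_tu_sq)\,ds\leq C(e^{-\lambda t}f(q)+1).\]
\item {\rm (\cite{Do23})} The set of surfaces with two non-parallel saddle connections of length at most $r$ has $\nu$-measure at most $Cr^4$.
\item {\rm (\cite{AG13}, combined with \cite{R87})} If $\psi_1,\psi_2\in L^2(\nu)$ have mean zero and $\partial_\theta$ is the derivative along rotations, then for $g\in G$,
\[\Big|\int\psi_1(gq)\psi_2(q)\,d\nu\Big|\leq C\Vert g\Vert^{-\lambda}\prod_{i=1}^2(\Vert\psi_i\Vert_2+\Vert\partial_\theta\psi_i\Vert_2).\]
\end{enumerate}
\end{theorem}

The spectral gap behind (4) is proved in \cite{AG13} for abelian and for quadratic differentials. Parts (1)--(3) are usually stated for abelian differentials without marked points. The general case follows by a standard construction. Every flat surface has a finite branched cover which is an abelian differential and whose zeros are precisely the preimages of the singular points. Up to normalization of the area, the cover has the same holonomy vectors. On a finite cover of $\M$, this defines an equivariant finite-to-one map onto an affine invariant manifold, and the map respects the invariant measures.

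By (2) and invariance of $\nu$ we have $\int\min\{f,R\}d\nu\leq\int\min\{C(e^{-\lambda t}f+1),R\}d\nu$. Letting first $t$ and then $R$ tend to infinity shows that $f\in L^1(\nu)$.

For $r,L,\sigma>0$ let $\Omega(r,L,\sigma)$ be the set of all $q\in\M$ such that $\ell(q)\geq r$ and $|v\wedge w|\geq\sigma|v||w|$ for all non-parallel holonomy vectors $v,w$ of length at most $L$.

\begin{lemma}\label{angle}
For $\sigma\leq1$, the set $\{\ell\geq r\}-\Omega(r,L,\sigma)$ has measure at most $CL^4\sigma$.
\end{lemma}
\begin{proof}
Let $q$ belong to this set, and let $v,w$ violate the condition. For a set of angles $\theta$ of measure at least $\sigma$, the lines through $r_\theta v$ and $r_\theta w$ are $C\sigma$-close to the vertical. If $e^{-2t}=\sigma$, then $a_tr_\theta q$ has two non-parallel saddle connections of length at most $CL\sqrt\sigma$. Integrate over $q$ and $\theta$ and apply Theorem \ref{known}(3).
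\end{proof}

The next notion allows us to treat flat and hyperbolic lengths at the same time.

\begin{definition}
A Borel assignment $q\mapsto V(q)\subset\R^2-\{0\}$ is \emph{admissible} if
\begin{enumerate}
\item $V(gq)=gV(q)$ for $g\in G$, and each line through $0$ meets $V(q)$ either in a pair $\pm v$ or not at all;
\item each $v\in V(q)$ is parallel to a saddle connection of length at most $|v|$.
\end{enumerate}
We put $\rho(q)=\inf\{|v|\mid v\in V(q)\}$, so that $\rho\geq\ell$.
\end{definition}

For a Borel function $\psi\geq0$ on $\R^2$ let $\hat\psi(q)=\sum_{v\in V(q)}\psi(v)$. The functional $\psi\mapsto\int\hat\psi\,d\nu$ is a $G$-invariant measure on $\R^2-\{0\}$. It is locally finite because $f$ is integrable. Hence we have the \emph{Siegel--Veech formula} \cite{V98}
\[\int\hat\psi\,d\nu=c(V)\int_{\R^2}\psi,\]
where $c(V)\leq C$. We need three examples.
\begin{itemize}
\item $V_{\rm sc}$ consists of the holonomy vectors of a shortest saddle connection in each direction. Here $\rho=\ell$ and $c(V_{\rm sc})=c(\M)$.
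\item $V_{\rm cyl}$ consists of the vectors $\pm v/\sqrt a$, where $v$ is the holonomy of the core and $a$ is the area of a cylinder which has the largest modulus in its direction. Here $\rho^{-2}$ is the largest modulus of any cylinder.
\item For $\eta\in(0,1)$, the family $V_\eta$ consists of the shortest vectors of $V_{\rm cyl}\cup\eta^{-1}V_{\rm sc}$ on each line. Here $c(V_\eta)\leq c(V_{\rm cyl})+\eta^2c(\M)$.
\end{itemize}

\section{Excursions along a horocycle}

In this section $V$ is any admissible family and $0<\eps\leq1/2$. Let $V^+(q)$ be the set of all $v=(x,y)\in V(q)$ with $y>0$. For such a vector put $s_v=-x/y$, so that
\begin{equation}\label{action}
a_tu_sv=(e^ty(s-s_v),e^{-t}y).
\end{equation}
Let $I_v$ be the open interval of length $\eps^2/y^2$ centered at $s_v$.

\begin{lemma}\label{dictionary}
Let $\tau\geq0$, and let $U$ be the union of the intervals $I_v$ over all $v\in V^+(q)$ with $\eps\leq y<\eps e^\tau$.
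\begin{enumerate}
\item If $\rho(a_tu_sq)\geq\eps$ for all $t\in[0,\tau+1]$, then $s\notin U$.
\item If $s\notin U$ and $\ell(u_sq)\geq2\eps$, then $\rho(a_tu_sq)\geq\eps$ for all $t\in[0,\tau]$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $s\in I_v$ and $e^t=\sqrt2y/\eps$, then $|a_tu_sv|<\eps$ by (\ref{action}). This shows (1). For (2), suppose that $|a_tu_sv|<\eps$ with $y\geq0$ and $t\in[0,\tau]$. Then $y<\eps e^\tau$ and $|x+sy|<\eps$. Since $|u_sv|\geq2\eps$, we have $y\geq\eps$. Now $2y^2|s-s_v|\leq|a_tu_sv|^2<\eps^2$, and so $s\in U$.
\end{proof}

The \emph{weight} of a subset of $V^+(q)$ is the sum of the numbers $y^{-2}$ over its elements. Call $v$ \emph{marginal} if either $y\leq2$ and $s_v\in[-2,3]$, or $y>2$ and $s_v$ is within distance $2/y^2$ of $0$ or $1$.

\begin{lemma}\label{weights}
\begin{enumerate}
\item For $j\geq0$, the vectors with $e^j\leq y<e^{j+1}$ and $|s_v|\leq2$ have weight at most $C(e^{-\lambda j}f(q)+1)$.
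\item The marginal vectors have weight at most $C\ell(q)^{-4}$.
\item For $L,T\geq1$, the vectors with $L\leq y\leq e^T$ and $|s_v|\leq\eps^2$ have weight at most $Cf(q)(L^{-4/5}+\eps^{4/5})+C\eps^2T$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{known}(1), $V(q)$ contains at most $Cf(q)$ vectors of length at most $10$.

(1) For each of the vectors in question, $|a_ju_sv|\leq4$ whenever $|s-s_v|\leq e^{-2j}$. Thus their number is at most $Ce^{2j}\int_{-3}^3f(a_ju_sq)ds$, and Theorem \ref{known}(2) applies.

(2) A marginal vector with $y\leq2$ satisfies $\ell(q)\leq|v|\leq4y\leq8$. These vectors have weight at most $Cf(q)\ell(q)^{-2}$. Any other marginal vector satisfies $e^k\leq y<e^{k+1}$ for an integer $k\geq0$, and $|a_ku_sv|\leq4$ for $s=0$ or $s=1$. For given $k$ there are at most $Ce^{6k/5}f(q)$ of them, with weight at most $Ce^{-4k/5}f(q)$. Now sum over $k$.

(3) If $e^k\leq y<e^{k+1}$ and $y\leq1/\eps$, then $|a_kv|\leq4$. As before, these vectors have weight at most $Ce^{-4k/5}f(q)$. The sum over $k\geq\lfloor\log L\rfloor$ is at most $CL^{-4/5}f(q)$.

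To the vectors with $y>1/\eps$ apply the matrix $a_{|\log\eps|}$. We obtain vectors $v'=(x/\eps,\eps y)$ of a surface $q'$ with $f(q')\leq\eps^{-6/5}f(q)$. They satisfy $|s_{v'}|\leq1$, and their second coordinates lie in $[1,e^T]$. By (1), their weight is at most $C(f(q')+T)$. The weight of the original vectors is $\eps^2$ times as large.
\end{proof}

Fix $T$ such that $N=e^{2T}$ is an integer and $\eps e^T\geq2$. Let
\[U(q)=\bigcup\{I_v\mid v\in V^+(q),\ \eps\leq y<\eps e^T\}.\]
For $0\leq i<N$ put $J_i=[i/N,(i+1)/N]$. The index $i$ is \emph{free} if $J_i\cap U(q)=\emptyset$, and it is \emph{blocked} if $J_i\subset U(q)$. Let $p^+(q)$ be the proportion of indices which are not free, and let $p^-(q)$ be the proportion of blocked indices.

Fix once and for all a smooth function $\beta\geq0$ of integral one with compact support in $(-1,1)\times(1,2)$. Then $\int\hat\beta\,d\nu=c(V)$. For a function $\phi$ on $\M$ define
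\[A_T\phi(q)=\frac1T\int_0^T\int_0^1\phi(a_tu_sq)\,ds\,dt.\]

\begin{proposition}\label{onestep}
Let $r\leq1\leq L$ and $\Omega=\Omega(r,8L,5\eps^2)$. Then
\begin{align*}
p^+(q)&\leq\eps^2T\,A_T\hat\beta(q)+E(q),\\
p^-(q)&\geq(1-\kappa)\,\eps^2T\,A_T(1_\Omega\hat\beta)(q)-E(q),
\end{align*}
where
\[E(q)=C\eps^2(\ell(q)^{-4}+|\log\eps|),\qquad
\kappa=C\big(r^{-6/5}(L^{-4/5}+\eps^{4/5})+\eps^2T\big).\]
\end{proposition}
\begin{proof}
Let $B$ be the set of vectors with $\eps\leq y<\eps e^T$ for which $I_v$ meets $[0,1]$. They satisfy $s_v\in[-1/2,3/2]$, so Lemma \ref{weights}(1),(2) gives $\#B\leq C\ell(q)^{-4}\eps^2N$. If $i$ is neither free nor blocked, then $J_i$ contains an endpoint of $I_v$ for some $v\in B$. Therefore $p^+(q)$ and $p^-(q)$ both differ from the length $|U(q)\cap[0,1]|$ by at most $C\eps^2\ell(q)^{-4}$. It suffices to estimate this length.

A change of variables in (\ref{action}) shows that
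\begin{equation}\label{unfold}
\int_\R\int_\R\beta(a_tu_sv)\,ds\,dt=y^{-2}.
\end{equation}
The integrand vanishes unless $\log(y/2)<t<\log y$ and $|s-s_v|<2/y^2$. If $v\in B$ is not marginal, this region lies in $[0,T]\times[0,1]$. Thus $B$ has weight at most $TA_T\hat\beta(q)+C\ell(q)^{-4}$, and the upper bound follows.

For the lower bound we may assume $\kappa\leq1$. Call $v$ \emph{good} if there is some $(t,s)\in[0,T]\times[0,1]$ with $\beta(a_tu_sv)>0$ and $a_tu_sq\in\Omega$. By (\ref{unfold}), the good vectors have weight at least $TA_T(1_\Omega\hat\beta)(q)$. A good vector which is not marginal satisfies $2<y<2e^T$ and $I_v\subset[0,1]$. Let $B'\subset B$ be the set of good non-marginal vectors with $y<\eps e^T$. By Lemma \ref{weights}(1),(2), its weight is at least
\begin{equation}\label{goodweight}
TA_T(1_\Omega\hat\beta)(q)-C(\ell(q)^{-4}+|\log\eps|).
\end{equation}

Fix $w=(x_w,y_w)\in B'$. Let $g_w=a_{\log y_w}u_{s_w}$. This is the unique matrix of the form $a_tu_s$ which maps $w$ to $(0,1)$. Choose $(t,s)$ as in the definition of a good vector. Then $g_w=ga_tu_s$, where $g$ is the corresponding matrix for $a_tu_sw\in(-1,1)\times(1,2)$. In particular $\Vert g\Vert\leq4$, and so $f(g_wq)\leq Cr^{-6/5}$.

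Suppose that $v=(x,y)\in B'-\{w\}$, that $y\geq y_w$, and that $I_v$ meets $I_w$. Then $|s_v-s_w|\leq\eps^2/y_w^2$. Hence $v'=g_wv=(x',y')$ satisfies
\[1\leq y'\leq e^T,\qquad 0<|s_{v'}|\leq\eps^2,\qquad|I_v|=(y')^{-2}|I_w|.\]
We claim that $y'>L$. Otherwise $v_1=g^{-1}(0,1)$ and $v_2=g^{-1}v'$ are non-parallel vectors in $V(a_tu_sq)$ of length at most $8L$. Since $|v_1|\geq1$, they satisfy
\[|v_1\wedge v_2|=|x'|\leq\eps^2|v'|\leq4\eps^2|v_1||v_2|.\]
As $V$ is admissible, this contradicts $a_tu_sq\in\Omega$.

By Lemma \ref{weights}(3), applied to $g_wq$, the total length of all these intervals $I_v$ is at most $\kappa|I_w|$. Ordering $B'$ by the second coordinate, we conclude that
\[\Big|\bigcup_{w\in B'}I_w\Big|\geq(1-\kappa)\sum_{w\in B'}|I_w|.\]
Together with (\ref{goodweight}), this is the lower bound.
\end{proof}

To iterate this estimate, define
\[q_i=a_Tu_{i/N}q,\qquad P\phi(q)=\frac1N\sum_{i=0}^{N-1}\phi(q_i).\]
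Since $a_Tu_{(i+s)/N}q=u_sq_i$, Theorem \ref{known}(2) yields
\begin{equation}\label{drift}
Pf\leq C(e^{-\lambda T}f+1),\qquad A_Tf\leq C(f/T+1).
\end{equation}
An \emph{interval of level $n$} is an interval $[k/N^n,(k+1)/N^n]\subset[0,1]$ with $k\in\mathbb Z$.

\begin{lemma}\label{iterate}
Let $0<\vartheta\leq1/8$ and $\alpha_\pm\leq1/2$. Suppose that $W:\M\to[0,\infty]$ satisfies $PW\leq\vartheta W+\vartheta$, and that $p^-\geq\alpha_-$ and $p^+\leq\alpha_+$ on $\{W\leq1\}$.
\begin{enumerate}
\item The set of all $s\in[0,1]$ with $\rho(a_tu_sq)\geq\eps$ for $t\in[0,nT+1]$ is covered by at most $N^n(1-\alpha_-+8\vartheta)^n(1+8W(q))$ intervals of level $n$.
\item If $W(q)\leq1$ and $\ell(q)\geq4\eps$, there are sets $[0,1]=F_0\supset F_1\supset\cdots$ with the following properties. The set $F_n$ is a union of intervals of level $n$, each of which contains at least $N(1-\alpha_+-2\vartheta)$ of the intervals of $F_{n+1}$. Moreover, $\rho(a_tu_sq)\geq\eps$ for $s\in F_n$ and $t\in[0,nT]$.
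\end{enumerate}
\end{lemma}
\begin{proof}
The map $s\mapsto Ns-i$ sends $J_i$ onto $[0,1]$. It sends $I_v$ onto the interval of the vector $a_Tu_{i/N}v\in V(q_i)$, whose second coordinate is $e^{-T}y$. Inductively, an interval $[s_0,s_0+N^{-n}]$ of level $n$ corresponds to the surface $a_{nT}u_{s_0}q$. The free and blocked indices of this surface describe the position of the subintervals of level $n+1$ relative to the intervals $I_v$ with $\eps e^{nT}\leq y<\eps e^{(n+1)T}$.

(1) By Lemma \ref{dictionary}(1), it suffices to count the intervals which are reached without using a blocked index. For $\omega=1+8W$ we have
\[\frac1N\sum_{i\text{ not blocked}}\omega(q_i)\leq1-p^-(q)+8\vartheta+8\vartheta W(q).\]
If $W(q)\leq1$, this is at most $(1-\alpha_-+8\vartheta)\omega(q)$. If $W(q)>1$, it is at most $2+W(q)\leq\omega(q)/2$, so the same bound holds. Iterate, and use $\omega\geq1$.

(2) If $W(q)\leq1$, then $W(q_i)>1$ for at most $2\vartheta N$ indices. At each step, retain the free indices with $W(q_i)\leq1$. The last assertion follows from Lemma \ref{dictionary}(2).
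\end{proof}

\section{The escape rate}

For an admissible family $V$ let
\[Z(\eps,\tau)=\{q\in\M\mid\rho(a_tq)\geq\eps\text{ for all }t\in[0,\tau]\}.\]
In this section we prove

\begin{theorem}\label{escape}
There is a number $\eps_0>0$ only depending on $\M$ such that, for $\eps<\eps_0$ and every admissible $V$, the upper and the lower limit of $-\frac1\tau\log\nu(Z(\eps,\tau))$ as $\tau\to\infty$ differ from $c(V)\eps^2$ by at most $C\eps^{2+1/50}$.
\end{theorem}

We need a drift function which is large wherever the averages in Proposition \ref{onestep} are far from their means. For $j\geq1$ let $D_j=\{g\in G\mid\Vert g\Vert\leq e^j\}$. Its Haar measure is comparable to $e^{2j}$. Let $S_j\psi(q)$ be the average of $\psi(gq)$ over $g\in D_j$. As $D_j$ is bi-invariant under rotations, Theorem \ref{known}(4) implies
\begin{equation}\label{gap}
\Big\Vert S_j\psi-\int\psi\,d\nu\Big\Vert_2\leq Ce^{-\lambda j}\Vert\psi\Vert_2.
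\end{equation}

\begin{lemma}\label{construct}
Let $\psi\geq0$ be a square integrable Borel function, let $\vartheta\in(0,1)$, and assume that $\vartheta e^{\lambda T}$ exceeds a constant only depending on $\M$. Then there is a Borel function $W_0\geq S_3\psi$ with
\[PW_0\leq\vartheta W_0+C\Vert\psi\Vert_2,\qquad\int W_0\,d\nu\leq2\Vert\psi\Vert_2.\]
\end{lemma}
\begin{proof}
The matrices $g_i=a_Tu_{i/N}$ satisfy $g_ig_j^{-1}=u_{i-j}$. Hence the sets $D_3g_i\subset D_{T+4}$ overlap with bounded multiplicity. Moreover, $D_{T+4}\subset D_{T+7}g$ for every $g\in D_3$. Thus there is a constant $C_0$ such that for every Borel function $\phi\geq0$,
\[PS_3\phi(q)\leq\frac CN\int_{D_{T+4}}\phi(gq)\,dg\leq C_0S_3S_{T+7}\phi(q).\]
Define $\psi_0=\psi$ and $\psi_{k+1}=C_0\max\{S_{T+7}\psi_k-\int\psi_kd\nu,0\}$. Then
\[PS_3\psi_k\leq S_3\psi_{k+1}+C_0\Vert\psi_k\Vert_2,\]
and $\Vert\psi_k\Vert_2\leq(\vartheta/2)^k\Vert\psi\Vert_2$ by (\ref{gap}). The function $W_0=\sum_{k\geq0}\vartheta^{-k}S_3\psi_k$ has the required properties.
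\end{proof}

\begin{proof}[Proof of Theorem \ref{escape}]
Write $c=c(V)$ and put
\[\gamma=\eps^{1/50},\qquad r=\gamma^{10},\qquad L=\gamma^{-17},\qquad\vartheta=\gamma^2.\]
Choose $T\in[\gamma\eps^{-2},\gamma\eps^{-2}+1]$ with $e^{2T}\in\mathbb N$. In Proposition \ref{onestep} we then have $\kappa=O(\gamma)$.

Fix a smooth probability density on $G$ supported in $D_1$. Convolve it with the indicator functions of $\{\ell\geq er\}$ and of $\Omega(er,8eL,5e^2\eps^2)$, and call the results $\chi^+$ and $\chi^-$. The function $\chi^+$ vanishes outside $\{\ell\geq r\}$ and equals one on $\{\ell\geq e^2r\}$. The function $\chi^-$ vanishes outside $\Omega=\Omega(r,8L,5\eps^2)$ and equals one on $\Omega(e^2r,8e^2L,5e^4\eps^2)$.

Let $\phi^\pm=\chi^\pm\hat\beta$. By Theorem \ref{known}(1), these functions and their first derivatives along $G$-orbits are $O(\gamma^{-11})$, and $\hat\beta\leq C\gamma f$ on $\{\ell<e^2r\}$. Consequently
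\begin{equation}\label{sandwich}
\phi^-\leq1_\Omega\hat\beta,\qquad\hat\beta\leq\phi^++C\gamma f,\qquad\int\phi^\pm d\nu=c+O(\gamma).
\end{equation}
For the integral of $\phi^-$ we also used Lemma \ref{angle}, which bounds the loss due to small angles by $C\gamma^{-11}L^4\eps^2=C\gamma^{21}$.

Define
\[\Delta(q)=\sum_\pm\Big|\frac1T\int_0^T\phi^\pm(a_tq)\,dt-\int\phi^\pm d\nu\Big|.\]
Theorem \ref{known}(4) gives $\Vert\Delta\Vert_2\leq C\gamma^{-11}T^{-1/2}\leq\gamma^{30}$. For $b,\tau\in[0,1]$ we have $a_t\bar u_ba_\tau=\bar u_{be^{-2t}}a_{t+\tau}$, and therefore $|\Delta(\bar u_ba_\tau q)-\Delta(q)|\leq C\gamma^{-11}/T\leq\gamma$. The map $(b,\tau,s)\mapsto\bar u_ba_\tau u_s$ is a smooth embedding of $[0,1]^3$ into $D_3$. It follows that
\begin{equation}\label{deviation}
\Big|A_T\phi^\pm(q)-\int\phi^\pm d\nu\Big|\leq\int_0^1\Delta(u_sq)\,ds\leq CS_3\Delta(q)+\gamma.
\end{equation}

Apply Lemma \ref{construct} to $\psi=\Delta/\gamma$ and put $W=W_0+\gamma^3f$. By (\ref{drift}), for small $\eps$ we have
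\[PW\leq\vartheta W+\vartheta,\qquad\int W\,d\nu\leq1/2.\]
Suppose that $W(q)\leq1$. Then $S_3\Delta(q)\leq\gamma$ and $\ell(q)\geq\gamma^{5/2}\geq4\eps$. In particular $E(q)=O(\gamma^2)$ and $A_Tf(q)=O(1)$. Proposition \ref{onestep}, together with (\ref{sandwich}) and (\ref{deviation}), shows that Lemma \ref{iterate} applies with $\alpha_\pm=c\gamma\pm C\gamma^2$.

Since $\nu$ is invariant under the matrices $u_s$,
\[\nu(Z(\eps,\tau))=\int\big|\{s\in[0,1]\mid u_sq\in Z(\eps,\tau)\}\big|\,d\nu(q).\]
As $\nu\{W\leq1\}\geq1/2$, we obtain for all $n$
\[\nu(Z(\eps,nT+1))\leq5(1-c\gamma+C\gamma^2)^n,\qquad
\nu(Z(\eps,nT))\geq\tfrac12(1-c\gamma-C\gamma^2)^n.\]
Finally, $-\frac1T\log(1-c\gamma+O(\gamma^2))=c\eps^2+O(\gamma\eps^2)$.
\end{proof}

\section{Bounded directions on a single surface}

The drift function of Section 4 is only known to be finite almost everywhere. To treat a prescribed surface we use the following results of Eskin, Mirzakhani and Mohammadi for abelian differentials (Theorem 2.11 and Proposition 2.13 of \cite{EMM15}).

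\begin{theorem}\label{EMM}
\begin{enumerate}
\item For $\phi\in C_c(\M)$ and $\eta>0$ there are finitely many proper affine invariant submanifolds ${\cal N}_j\subset\M$ with the following property. On each compact subset of $\M-\bigcup{\cal N}_j$ we have $|A_T\phi-\int\phi\,d\nu|<\eta$ for all large $T$.
\item For each affine invariant submanifold ${\cal N}$ there are a function $f_{\cal N}$ with values in $[1,\infty]$ and a number $b>0$ with the following properties. The function is infinite precisely on ${\cal N}$, and its sublevel sets are relatively compact in the complement of ${\cal N}$. It changes by a bounded factor under bounded subsets of $G$. For each $\vartheta>0$ and all sufficiently large $T$,
\[\frac1{2\pi}\int_0^{2\pi}f_{\cal N}(a_Tr_\theta q)\,d\theta\leq\vartheta f_{\cal N}(q)+b\quad\text{for all }q.\]
\end{enumerate}
\end{theorem}

For $|\theta|<\pi/2$ we have
\begin{equation}\label{rotation}
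r_\theta=\bar u_{\tan\theta}\,a_{\log\cos\theta}\,u_{-\tan\theta}.
\end{equation}
Conjugation by $a_t$ $(t\geq0)$ keeps the first two factors bounded. Hence in (2) the circle average may be replaced by $Pf_{\cal N}(q)$, after increasing $b$ by a fixed factor.

\begin{proof}[Proof of Theorem \ref{thm3}]
Passing to a cover of degree $d$ as in Section 2 divides $\ell$ by $\sqrt d$ and multiplies $c(\M)$ by $d$. So we may assume that $q$ is an abelian differential without marked points. Let $V=V_{\rm sc}$ and $c=c(\M)$. Since $a_t\bar u_ba_{-t}$ tends to the identity, (\ref{rotation}) shows that ${\rm Bad}(q,\eps)$ has the same dimension as
\[B(\eps)=\{s\in\R\mid\liminf_{t\to\infty}\ell(a_tu_sq)\geq\eps\}.\]

In a small period chart of $\M$, the saddle connections of bounded length fall into finitely many isotopy classes, whose holonomies are linear functions. Discard the null set where two of these holonomies are parallel without being parallel throughout the chart. A saddle connection can only appear or disappear by degenerating to a chain of parallel ones. So near each remaining point the same arcs are saddle connections, and the same pairs are parallel. Thus $\hat\beta$ is continuous almost everywhere. Moreover, for given $r$ and $L$, almost every point with $\ell>r$ is an interior point of $\Omega(r,8L,\sigma)$ for some $\sigma>0$.

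Fix a small number $\eta>0$. Choose $r$ with $\int_{\{\ell>r\}}\hat\beta\,d\nu>c-\eta$, and then $L$ with $r^{-6/5}L^{-4/5}<\eta$. By the previous paragraph and Theorem \ref{known}(1), there are a number $\sigma>0$ and functions $\phi^\pm\in C_c(\M)$ with
\[\phi^-\leq1_{\Omega(r,8L,\sigma)}\hat\beta,\quad\hat\beta\leq\phi^++\eta f,\quad
\int\phi^-d\nu>c-\eta,\quad\int\phi^+d\nu<c+\eta.\]
Let ${\cal N}_j$ be the submanifolds given by Theorem \ref{EMM}(1) for $\phi^+,\phi^-$ and $\eta$, and put $F=f+\sum_jf_{{\cal N}_j}$. The orbit of $q$ is dense in $\M$, so $F$ is finite on this orbit.

Let $\vartheta=\eta^2$. There is a number $b\geq F(q)$ such that $PF\leq\vartheta F+b$ for all large $T$. Then $W=\vartheta F/b$ satisfies $PW\leq\vartheta W+\vartheta$ and $W(q)\leq1$. The set $\{W\leq1\}$ is relatively compact in $\M-\bigcup{\cal N}_j$ and does not depend on $\eps$.

Now let $\eps$ be small, and choose $T\in[\eta\eps^{-2},\eta\eps^{-2}+1]$ with $e^{2T}\in\mathbb N$. In Proposition \ref{onestep} we have $\kappa=O(\eta)$. On $\{W\leq1\}$ we have $E\leq\eta^2$, $A_Tf\leq C$ and $|A_T\phi^\pm-\int\phi^\pm d\nu|<\eta$. Hence Lemma \ref{iterate} applies with $\alpha_\pm=c\eta\pm C\eta^2$.

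The set $\bigcap F_n$ from the second part of that lemma is contained in $B(\eps)$. By the mass distribution principle, its dimension is at least
\[1+\frac{\log(1-\alpha_+-2\vartheta)}{2T}\geq1-\frac{c+C\eta}{2}\,\eps^2.\]
By the first part of the lemma, for each $q'$ in the orbit of $q$ the set
\[\{s\in[0,1]\mid\ell(a_tu_sq')\geq\eps\text{ for all }t\geq0\}\]
has dimension at most $1-\frac12(c-C\eta)\eps^2$. Countably many affine images of such sets, with $q'=a_{nT}u_{k/N^n}q$, cover $B(\eps')$ for every $\eps'>\eps$. Since $\eta$ was arbitrary and $C$ does not depend on $\eta$, the theorem follows.
\end{proof}

\section{Entropy and periodic orbits}

Pass to a torsion free subgroup of finite index in the mapping class group, and separate the branches of the immersion. This replaces $\M$ by a manifold $\hat\M$ with a proper equivariant finite-to-one map onto $\M$. Ergodic measures lift to $\hat\M$, and neither their entropy nor the topological entropy of a compact invariant set is affected. We keep the notation $\nu$ and $Z(\eps,\tau)$ for the lifts.

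Let $\hat\M^*=\R_+\times\hat\M$ be the cone of differentials of arbitrary area. In period coordinates it is modelled on $H\oplus iH$, where $H$ is a real vector space of dimension $h$, and $a_t(\xi+i\zeta)=e^t\xi+ie^{-t}\zeta$. The Lebesgue measure on the cone is $\nu^*=r^{2h-1}dr\,d\nu$. It determines a volume on $H$ which is invariant under parallel transport.

We use the Finsler norm
\[\Vert v\Vert_q=\sup_\sigma\frac{|v(\sigma)|}{|{\rm hol}_q(\sigma)|}\]
of Avila, Gou\"ezel and Yoccoz, where $\sigma$ runs through the saddle connections of $q$. It is continuous, the induced distance $d$ is complete, and $\log\ell$ is $1$-Lipschitz (Section 2 of \cite{AGY06}). Parallel transport along a path of length $l$ changes norms by a factor of at most $e^l$ (Section 5 of \cite{AG13}). Integrating this inequality shows the following. If $\Vert v\Vert_q\leq1/2$, then the straight segment from $q$ to $q+v$ exists, and its length is at most $-\log(1-\Vert v\Vert_q)\leq2\Vert v\Vert_q$.

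The modulus $\mu$ of a cylinder also varies slowly. Let $\sigma_0$ be the core curve. Locally, $\mu$ is the minimum of finitely many functions $|{\rm Im}({\rm hol}(\sigma)/{\rm hol}(\sigma_0))|$, where $\sigma$ crosses the cylinder and $|{\rm hol}(\sigma)/{\rm hol}(\sigma_0)|\leq\mu+1$ at the base point. So along a path of unit speed we have
\begin{equation}\label{modulus}
|\mu'|\leq2(\mu+1),
\end{equation}
and the cylinder persists as long as $\mu$ remains bounded away from zero.

Define
\[B(q,\tau,\delta)=\{z\in\hat\M^*\mid d(a_tq,a_tz)<\delta\text{ for all }t\in[0,\tau]\}.\]
The following is a version of the volume lemma of Bowen and Ruelle \cite{BR75}. Its lower bound only involves the endpoints of the orbit segment.

\begin{lemma}\label{volume}
Let $Y\subset\hat\M$ be compact. For every sufficiently small $\delta>0$ there is a number $A>1$ such that for all $\tau\geq0$ the following holds.
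\begin{enumerate}
\item If $q,a_\tau q\in Y$, then $\nu^*(B(q,\tau,\delta))\geq A^{-1}e^{-h\tau}$.
\item If $a_tq\in Y$ for all $t\in[0,\tau]$, then $\nu^*(B(q,\tau,\delta))\leq Ae^{-h\tau}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $b>0$ let $R(b)$ be the set of all $\xi+i\zeta$ with $\Vert e^\tau\xi\Vert_{a_\tau q}\leq b$ and $\Vert\zeta\Vert_q\leq b$. If $q,a_\tau q\in Y$, its volume is comparable to $b^{2h}e^{-h\tau}$, with constants depending on $Y$.

A saddle connection with holonomy $x+iy$ at $q$ contributes $|\xi(\sigma)|/|x+ie^{-2t}y|$ to $\Vert e^t\xi\Vert_{a_tq}$. Hence this norm is nondecreasing in $t$. In the same way, $\Vert e^{-t}\zeta\Vert_{a_tq}$ is nonincreasing (compare \cite{AG13}). For $v\in R(\delta/5)$ we thus have $\Vert a_tv\Vert_{a_tq}\leq2\delta/5$ on $[0,\tau]$, and so $q+v\in B(q,\tau,\delta)$. For small $\delta$ the map $v\mapsto q+v$ is injective on $R(\delta/5)$. This shows (1).

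For small $\delta$ and $q'\in Y$, each point within distance $\delta$ of $q'$ can be written uniquely as $q'+v$ with $\Vert v\Vert_{q'}\leq2\delta$. In the situation of (2), let $q+v\in B(q,\tau,\delta)$. By continuity in $t$, we get $\Vert a_tv\Vert_{a_tq}\leq2\delta$ for all $t\in[0,\tau]$. Hence $v\in R(2\delta)$.
\end{proof}

\begin{proposition}\label{entropy}
Let $V$ be one of the families $V_{\rm sc},V_{\rm cyl},V_\eta$, and let $\eps<\min\{\eps_0,1/2\}$.
\begin{enumerate}
\item Every ergodic $\Phi^t$-invariant probability measure $\mu$ on $\M$ has entropy $h_\mu\leq h$. If $\rho\geq\eps$ holds $\mu$-almost everywhere, then
\[h_\mu\leq h-c(V)\eps^2+C\eps^{2+1/50}.\]
\item If $V=V_{\rm sc}$ or $V=V_\eta$, then $K(V,\eps)=\{q\mid\rho(a_tq)\geq\eps\text{ for all }t\}$ is compact, and
\[\htop(K(V,\eps))\geq h-c(V)\eps^2-C\eps^{2+1/50}.\]
\end{enumerate}
\end{proposition}
\begin{proof}
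We work on $\hat\M$. The flow extends continuously to the one-point compactification. Since $\log\ell$ is Lipschitz, the inclusion of $(\hat\M,d)$ into this compactification is uniformly continuous. By (\ref{modulus}), the function $\min\{\rho,1\}$ is continuous.

(1) Choose $t_0>0$ such that $a_{t_0}$ is ergodic for $\mu$, and a compact set $Y\subset{\rm supp}\,\mu$ with $\mu(Y)>3/4$. For $\tau\in t_0\mathbb N$ let $E_\tau$ be a maximal $(\tau,2\delta)$-separated subset of $Y\cap a_{-\tau}Y$. The balls $B(q,\tau,2\delta)$ $(q\in E_\tau)$ cover a set of $\mu$-measure greater than $1/2$. Katok's entropy formula (Theorem 1.1 of \cite{K80}), applied on the compactification, gives
\[h_\mu\leq\limsup_{\delta\to0}\,\limsup_{\tau\to\infty}\frac1\tau\log\#E_\tau.\]
The balls $B(q,\tau,\delta)$ $(q\in E_\tau)$ are disjoint. For small $\delta$ they consist of differentials whose area is close to one. By Lemma \ref{volume}(1) we have $\#E_\tau\leq CAe^{h\tau}$, and hence $h_\mu\leq h$.

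Now assume that $\rho\geq\eps$ on the support of $\mu$, and let $\eps'<\eps$. By the Lipschitz bound for $\log\ell$ and by (\ref{modulus}), for small $\delta$ all these balls lie in the cone over $Z(\eps',\tau)$. Therefore $\#E_\tau\leq CAe^{h\tau}\nu(Z(\eps',\tau))$. Apply Theorem \ref{escape} and let $\eps'\to\eps$.

(2) The set $Y=\{\rho\geq\eps\}$ is compact. Fix a small $\delta$, and let $E_\tau$ be a maximal $(\tau,\delta)$-separated subset of $Z(\eps,\tau)$. The balls $B(q,\tau,2\delta)$ $(q\in E_\tau)$ cover $\{e^rz\mid z\in Z(\eps,\tau),|r|<\delta\}$. By Lemma \ref{volume}(2),
\[\limsup_{\tau\to\infty}\frac1\tau\log\#E_\tau\geq h+\limsup_{\tau\to\infty}\frac1\tau\log\nu(Z(\eps,\tau)).\]
As in the proof of the variational principle (Theorem 8.6 of \cite{W82}), the empirical measures of these orbit segments under $a_1$ accumulate at an $a_1$-invariant measure whose entropy is at least the left hand side. This measure is supported in the closed set $Z(\eps,1)$, and hence in $K(V,\eps)$. Theorem \ref{escape} completes the proof.
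\end{proof}

For compact invariant subsets of a finite cover of ${\cal Q}(S)$, inequalities of the following type appear in \cite{H10}. The argument for the second part is the one used there.

\begin{lemma}\label{periodic}
\begin{enumerate}
\item If $K$ is a compact invariant subset of $\M$ or of ${\cal Q}(S)$, then $\overline\delta(K)\leq\htop(K)$.
\item If $K\subset\M$ is compact and invariant and $U$ is a neighborhood of $K$ in $\M$, then $\underline\delta(U)\geq\htop(K)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Equip the space of marked differentials with a complete Riemannian metric which is invariant under the mapping class group. Let $\hat K$ be the preimage of $K$ in the quotient by a torsion free subgroup of finite index. Let $\delta$ be smaller than the injectivity radius along $\hat K$. Choose an $(r,\delta)$-spanning set $E\subset\hat K$ of minimal cardinality, and for each $z\in E$ a marked lift $\tilde z$.

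A periodic orbit in $K$ of period $\tau\leq r$ has a marked lift $\Phi^t\tilde q$ which stays $\delta$-close to $\Phi^t\tilde z$ for $t\in[0,r]$, for some $z\in E$. We have $\Phi^\tau\tilde q=\phi\tilde q$ for a pseudo-Anosov mapping class $\phi$. Then $\phi\tilde z$ lies within distance $2\delta$ of $\{\Phi^t\tilde z\mid0\leq t\leq r\}$. The action on the preimage of $K$ is proper and cocompact, so for given $z$ there are at most $C_K(r+1)$ such mapping classes. Each of them has a unique axis, and hence it accounts for at most two periodic orbits (the sign of an abelian differential may be changed). Thus $n_K(r)\leq2C_K(r+1)\#E$.

(2) We may work on $\hat\M$. By the variational principle we may also assume that $K$ is the support of an ergodic measure. Compact invariant subsets of strata are uniformly hyperbolic (\cite{F02}, see also Section 4 of \cite{AG13}). So the Anosov closing lemma \cite{FH19} applies to $K$ in the manifold $\hat\M$.

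Let $0<\delta'\ll\delta$. By transitivity and compactness, there is a number $R$ such that any two points of $K$ are joined, up to errors $\delta'$, by an orbit segment in $K$ of length in $[1,R]$. Hence each orbit segment of length $\tau$ in $K$ extends to a closed pseudo-orbit with two jumps of size at most $\delta'$. For small $\delta'$, the closing lemma yields a periodic orbit in $U$ of period at most $\tau+R+1$ which follows the given segment at distance at most $\delta/4$.

Applied to a $(\tau,\delta)$-separated subset of $K$, this produces a $(\tau,\delta/2)$-separated set of periodic points. At most $C(\tau+R+1)/\delta$ of them lie on one orbit. Let $\tau\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
For $\eps'>\eps$ the set $\{\ell>\eps\}$ is a neighborhood of $K_{\eps'}(\M)$. By Lemma \ref{periodic},
\[\htop(K_{\eps'}(\M))\leq\underline\delta(K_\eps(\M))\leq\overline\delta(K_\eps(\M))\leq\htop(K_\eps(\M)).\]
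Estimate the outer terms using Proposition \ref{entropy} for $V_{\rm sc}$ and the variational principle, and let $\eps'\to\eps$.
\end{proof}

\section{The thick part of moduli space}

In this section $\M\subset{\cal Q}(S)$ is the principal stratum, so $h=6g-6+2m$. We first identify the relevant constant.

\begin{lemma}\label{constant}
We have $c(V_{\rm cyl})=2\carea$.
\end{lemma}
\begin{proof}
We claim that almost no $q$ has two distinct parallel cylinders. Otherwise two cylinders remain parallel on an open subset of a period chart, and the ratio of their holonomies is a real constant there. By the Gauss--Bonnet theorem, their core curves $\sigma_1,\sigma_2$ are essential and not homotopic, and they are disjoint. The map which sends a differential to its vertical measured foliation is open. So the intersection numbers with $\sigma_1$ and $\sigma_2$ are proportional on an open set of measured foliations. This is impossible, because they are two of the Dehn--Thurston coordinates for a pants decomposition containing $\sigma_1$ and $\sigma_2$.

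Thus, almost surely, every cylinder contributes two vectors to $V_{\rm cyl}$. By the Siegel--Veech formula there is a measure $\varsigma$ on $(0,1]$ such that the mean number of cylinders with area in a Borel set $E$ and circumference at most $R$ is $\varsigma(E)\pi R^2$. By definition, $\carea=\int a\,d\varsigma(a)$. The mean number of vectors in $V_{\rm cyl}$ of length at most $R$ is $2\int\pi(R\sqrt a)^2d\varsigma(a)=2\carea\pi R^2$.
\end{proof}

Coarse comparisons between conformal annuli and flat cylinders are well known. We need one without a multiplicative error.

\begin{lemma}\label{annulus}
Suppose that the punctured Riemann surface underlying $q\in\M$ contains an embedded annulus of modulus $\mu$ whose core is neither contractible nor peripheral. Then $q$ has a cylinder of modulus at least $\mu-C(1+|\log\ell(q)|)$, provided that this number is positive.
\end{lemma}
\begin{proof}
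Identify the annulus with $\{z\in\mathbb C/\mathbb Z\mid0<{\rm Im}\,z<\mu\}$. Write $q=\phi(z)dz^2$ with $\phi=\sum_kb_ke^{2\pi ikz}$, and put $D(z)=\min\{{\rm Im}\,z,\mu-{\rm Im}\,z\}$. Since $q$ has area one, within distance one of either boundary component there is a horizontal circle over which the integral of $|\phi|$ is at most one. Estimating the Fourier coefficients on these two circles gives
\[|\phi(z)-b_0|\leq3e^{-2\pi(D(z)-1)}\quad\text{whenever }D(z)\geq2.\]
Choose $D_0\geq2$ with $3e^{-2\pi(D_0-1)}\leq\ell(q)^2/100$ and $D_0\leq C(1+|\log\ell(q)|)$. We may assume that $\mu>2D_0+2$.

The middle circle has flat length at least $\ell(q)$, so $|b_0|\geq0.99\,\ell(q)^2$. Hence on $\{D>D_0\}$ the function $\phi$ has a square root $\psi$ with $|\psi/\sqrt{b_0}-1|\leq\frac1{50}e^{-2\pi(D-D_0)}$. Let $w$ be the integral of $\psi\,dz$ over the middle circle, and let $F$ be a primitive of $\psi/w$ on the strip which covers $\{D>D_0\}$. Then
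\[F(z+1)=F(z)+1,\qquad|F'-1|\leq\tfrac1{20}e^{-2\pi(D-D_0)}.\]
As ${\rm Re}\,F'>0$ on a convex domain, $F$ is injective. It descends to an embedding of $\{D>D_0\}$ into $\mathbb C/\mathbb Z$, and $q=w^2dF^2$. Moreover, $F(z)-z$ differs from a constant by less than one. Thus the image contains a straight cylinder of modulus $\mu-2D_0-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{periodic}(1), it suffices to bound $\htop(K_\eps)$ from above and $\underline\delta(K_\eps)$ from below.

An ergodic measure $\mu$ on $K_\eps$ gives full mass to one component of a stratum. If this is not the principal stratum, its dimension is at most $h-1$, and Proposition \ref{entropy}(1) for this component gives $h_\mu\leq h-1$. Suppose that $\mu(\M)=1$. By the Schwarz lemma, the core of a cylinder of modulus greater than $\pi/\eps$ is homotopic to a hyperbolic geodesic shorter than $\eps$. Hence for $V=V_{\rm cyl}$ we have $\rho\geq\sqrt{\eps/\pi}$ on $K_\eps\cap\M$. Proposition \ref{entropy}(1) and Lemma \ref{constant} yield
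\[h_\mu\leq h-\frac2\pi\carea\,\eps+C\eps^{1+1/100}.\]
The upper bound follows from the variational principle.

For the lower bound let $V=V_\eta$ with $\eta=\eps$, so that $c(V)\leq2\carea+C\eps^2$. Define $\eps_1>0$ by $\eps_1^{-2}=\pi/\eps-\eps^{-1/2}$. Then $\eps_1^2=\eps/\pi+O(\eps^{3/2})$. Let $U=\{q\in\M\mid\rho(q)>\eps_1\}$. If $q\in U$, then $\ell(q)>\eps\eps_1$, and every cylinder of $q$ has modulus smaller than $\pi/\eps-\eps^{-1/2}$.

Suppose that the hyperbolic surface underlying $q\in U$ has a closed geodesic of length $l<\eps$. For small $\eps$ we may take it to be simple, and its standard collar has modulus
\[\frac2l\arctan\frac1{\sinh(l/2)}\geq\frac\pi l-1.\]
By Lemma \ref{annulus}, $q$ has a cylinder of modulus at least $\pi/\eps-C|\log\eps|$. This is a contradiction when $\eps$ is small. Hence every orbit contained in $U$ lies in $K_\eps$.

For $\eps'>\eps_1$, the set $U$ is a neighborhood of $K(V,\eps')$. By Lemma \ref{periodic}(2) and Proposition \ref{entropy}(2), letting $\eps'\to\eps_1$ gives
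\[\underline\delta(K_\eps)\geq h-c(V)\eps_1^2-C\eps_1^{2+1/50}\geq h-\frac2\pi\carea\,\eps-C\eps^{1+1/100}.\qedhere\]
\end{proof}

\noindent{\bf Remarks:}

1. The exponents $1/50$ and $1/100$ have not been optimized. For the torus, the expansion in \cite{He92} shows that the true error in Theorems \ref{thm2} and \ref{thm3} has order $\eps^4|\log\eps|$. We do not prove an error term of this strength in general.

2. We obtain no rate in Theorem \ref{thm3}, because Theorem \ref{EMM}(1) is not effective. The proof of Theorem \ref{thm1} does not use that result or the classification of orbit closures.

\end{document}
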